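# Isomorphism of Smooth Affine Varieties Is Undecidable

Claude

*Autonomous unpublished manuscript*

## Abstract

Many questions about polynomials can be answered by writing down a polynomial system and testing it for solvability. Bläser, Dutta and Jindal showed that this approach is optimal for the affine projection problem, which is as hard as Hilbert's Nullstellensatz $\mathsf{HN}_k$ over the ground field $k$. Their reduction places an instance in the low-degree part of a polynomial and uses terms of dominating degree to control all possible substitutions.

We consider substitutions of unbounded degree and prove that no algorithm decides whether two algebraic varieties are isomorphic. This answers a question of Totaro recorded by Poonen. The result holds over every field, including $\mathbb C$ and finite fields. It holds for smooth rational affine hypersurfaces of a fixed dimension, even when one of the two hypersurfaces is fixed.

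The same construction shows that isomorphism of finitely generated commutative rings is undecidable, and so is equivalence of polynomials under polynomial automorphisms. Over $\mathbb Z$, $\mathbb Q$, finite fields and algebraically closed fields, these problems are many-one equivalent to $\mathsf{HN}_{\mathbb Z}$.

## 1 Introduction

A standard way to search for a map between two algebraic objects is to treat its coefficients as unknowns. The search then becomes an instance of the following problem, where $R$ is a commutative ring.

$\mathsf{HN}_R$ (Hilbert's Nullstellensatz over $R$): Given finitely many polynomials, decide whether they have a common zero with coordinates in $R$.

All input polynomials in this paper have integer coefficients. The problem $\mathsf{HN}_R$ is decidable when $R$ is a finite or algebraically closed field. By the Davis–Putnam–Robinson–Matiyasevich theorem [Mat70], $\mathsf{HN}_{\mathbb Z}$ is complete for the recursively enumerable (r.e.) sets.

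The method of unknown coefficients needs a bound on the degree of the map. For affine substitutions, the bound is part of the problem. Kayal [Kay12] proved that it is $\mathsf{NP}$-hard to decide whether one polynomial is an affine projection of another. Bläser, Dutta and Jindal [BDJ25] strengthened this to $\mathsf{HN}_k$-hardness over every field $k$. We study two problems that come with no degree bound.

### 1.1 Isomorphism of Varieties and Commutative Rings

**Problem 1.1** ($\mathsf{Iso}_R$). Given two finitely presented commutative $R$-algebras, decide whether they are isomorphic as $R$-algebras.

For a field $R$, this contains the isomorphism problem for affine varieties. For $R=\mathbb Z$, it is the isomorphism problem for finitely generated commutative rings. Poonen's survey [Poo14] lists both the ring problem and the isomorphism problem for varieties over $\overline{\mathbb Q}$ as open. It attributes to Totaro the question of whether the latter is undecidable.

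Algorithms are known in special cases. Grunewald and Segal [GS80] treat rings whose additive group is finitely generated. Yasuda [Yas23] treats several classes of projective schemes, including those of dimension one and smooth varieties with big canonical or anticanonical sheaf.

The closest negative results that we know concern other kinds of maps. Poonen [Poo11] proved that one cannot decide whether a variety has an automorphism moving a given point into a given subvariety. Kanel-Belov and Chilikov [KC19] proved that one cannot decide whether one affine variety embeds into another in characteristic zero; see also Kollár [Kol20]. We prove undecidability for isomorphism itself, with no side conditions and in every characteristic.

### 1.2 Equivalence of Polynomials under Automorphisms

A *polynomial automorphism* over $R$ is a polynomial self-map of affine space over $R$ that has a polynomial inverse over $R$.

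**Problem 1.2** ($\mathsf{PolyEquiv}_R$). Given polynomials $f$ and $g$, decide whether $f\circ\Phi=g$ for some polynomial automorphism $\Phi$ over $R$.

Over $\mathbb C$, the version with affine $\Phi$ is decidable, since it is an instance of $\mathsf{HN}_{\mathbb C}$. We show that the unrestricted version is not.

## 2 Our Results

All reductions below are computable many-one reductions. One construction handles both problems and all fields.

**Theorem 2.1.** *There are an integer $M$, a polynomial $E\in\mathbb Z[z_1,\dots,z_M]$, and an algorithm that turns each instance $S$ of $\mathsf{HN}_{\mathbb Z}$ into a polynomial $E_S\in\mathbb Z[z_1,\dots,z_M]$, with the following properties.*

1. *Over every field, $E$ and $E_S$ are absolutely irreducible and define smooth rational hypersurfaces.*
2. *If $S$ has an integer solution, then $E_S\circ\Phi=E$ for a polynomial automorphism $\Phi$ over $\mathbb Z$.*
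3. *If $S$ has no integer solution, then there is no field $k$ for which $k[z]/(E_S)$ and $k[z]/(E)$ are isomorphic as $k$-algebras.*

**Corollary 2.2.** *For every nonzero commutative ring $R$, the problems $\mathsf{Iso}_R$ and $\mathsf{PolyEquiv}_R$ are undecidable. If $R$ is $\mathbb Z$, $\mathbb Q$, a finite field or an algebraically closed field, both are many-one equivalent to $\mathsf{HN}_{\mathbb Z}$.*

*Proof.* An equivalence over $\mathbb Z$ gives one over $R$, and hence an isomorphism over $R$. This in turn gives an isomorphism over a residue field of $R$. So Theorem 2.1 reduces $\mathsf{HN}_{\mathbb Z}$ to both problems.

Conversely, fix a degree bound for a map, its inverse, and the cofactors witnessing the required ideal memberships. The existence of these data is an instance of $\mathsf{HN}_R$, which is r.e. for the listed rings. Trying all bounds shows that both problems are r.e., so they reduce to $\mathsf{HN}_{\mathbb Z}$. ∎

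Since $\mathsf{HN}_{\mathbb C}$ is decidable, the same argument gives the following.

**Corollary 2.3.** *No computable function of the defining equations bounds the least degree of a pair of mutually inverse maps between two isomorphic smooth affine hypersurfaces over $\mathbb C$.*

**Remark 2.4.** We do not optimize $M$. Our results do not address isomorphism restricted to projective varieties, or birational equivalence.

### 2.1 Proof Idea for Theorem 2.1

The reduction in [BDJ25, Section 5] adds terms of large degree to a polynomial that carries the instance. These terms cannot cancel under an unwanted substitution, so comparing degrees determines the shape of every admissible substitution. Our proof also compares degrees, using a polynomial
$$F=x_1x_2\cdots x_N+(\text{terms of degree at most two in }x),$$
in which every $x_i^2$ has coefficient one.

Under a nonlinear substitution, the dominating term can cancel. We show that this is essentially caused only by the *Vieta involutions*, which exchange the two roots of $F$ in one variable. When cancellation occurs and at least three substituted polynomials are nonconstant, one of these involutions lowers the degree. This lets us prove that the involutions generate all automorphisms of a suitable open subset $X$ of affine space.

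The quadratic part of $F$ remains available to carry a computation. We choose it so that the involutions act on two invariant subspaces through two prescribed lists of reflections. Moving a pair of marked subvarieties to another pair then amounts to membership in a subgroup of a direct product. A variant of Mihailova's construction [Mih58] makes this membership problem complete for the r.e. sets. Finally, we delete the marked subvarieties and pass to an affine bundle over the complement. The total space is a smooth affine hypersurface.

Several ingredients are classical. Descent by Vieta involutions goes back to Markov and Hurwitz. Automorphism groups of this kind were determined for Markov-type cubic surfaces by Èl'-Huti [ElH74] and for the Markov–Hurwitz polynomial by Hu, Tan and Zhang [HTZ18]. Modifying a variety to cut its automorphism group down to a stabilizer is used by Lesieutre [Les18]. The affine bundle is Jouanolou's device [Jou73], and recovering its base is a cancellation statement in the spirit of Iitaka and Fujita [IF77]. We prove directly all the geometric statements that we need.

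## 3 Preliminaries

We write $[n]=\{1,\dots,n\}$. For a polynomial map $g$, we write $g^*f=f\circ g$.

### 3.1 Degree Functions

A *degree function* on a domain $R$ is a map $\deg:R\to\mathbb Z_{\ge0}\cup\{-\infty\}$ that takes the value $-\infty$ exactly at $0$ and satisfies
$$\deg(ab)=\deg a+\deg b,\qquad \deg(a+b)\le\max(\deg a,\deg b).$$
Units have degree zero, and $\deg(a+b)=\deg a$ whenever $\deg b<\deg a$. It follows that an element of positive degree is transcendental over the subring of elements of degree at most zero.

### 3.2 Groups Generated by Involutions

Let
$$C_m=\langle \tau_1,\dots,\tau_m\mid \tau_1^2=\dots=\tau_m^2=1\rangle.$$
A *reflection* of $C_m$ is a conjugate of some $\tau_i$. The next lemma is derived from the Novikov–Boone theorem in Appendix A.

**Lemma 3.1.** *There are an even integer $m\ge4$, an integer $n\ge m$, and reflections $\tau_{b,j}\in C_m$ for $b\in\{0,1\}$ and $j\in[n]$, with the following properties.*

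1. *We have $\tau_{0,j}=\tau_{1,j}=\tau_j$ for $j\le m$.*
2. *Let $G\le C_m\times C_m$ be generated by the pairs $(\tau_{0,j},\tau_{1,j})$. From an instance $S$ of $\mathsf{HN}_{\mathbb Z}$ one can compute $w_S\in C_m$ such that $S$ is solvable if and only if $(1,w_S)\in G$.*

We fix these data for the rest of the paper.

### 3.3 A Reflection Representation

Let $\lambda$ be a variable. On $\mathbb Z[\lambda]^m$, with standard basis $e_1,\dots,e_m$, put
$$q(v)=\sum_i v_i^2-\lambda\sum_{i<j}v_iv_j,\qquad \langle v,v'\rangle=q(v+v')-q(v)-q(v').$$
If $q(\beta)=1$, then $v\mapsto v-\langle v,\beta\rangle\beta$ is an involution preserving $q$. We let $\tau_i$ act by the involution with $\beta=e_i$. Explicitly, it replaces $v_i$ by $-v_i+\lambda\sum_{j\ne i}v_j$ and keeps the other coordinates.

A conjugate $w\tau_iw^{-1}$ acts by the involution with $\beta=we_i$. Hence there are vectors $\beta_{b,j}\in\mathbb Z[\lambda]^m$ with
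$$q(\beta_{b,j})=1,\qquad \tau_{b,j}v=v-\langle v,\beta_{b,j}\rangle\beta_{b,j},\tag{1}$$
and $\beta_{b,j}=e_j$ for $j\le m$. Set $p=(1,-1,\dots,1,-1)$.

**Lemma 3.2.** *For every field $k$ and every $w\in C_m\setminus\{1\}$, we have $wp\ne p$ in $k[\lambda]^m$.*

*Proof.* Write $w$ as a word of length $d\ge1$ with no two equal adjacent letters, and let $\tau_i$ be its leftmost letter. We claim that coordinate $i$ of $wp$ has degree $d$ in $\lambda$, while all other coordinates have smaller degree.

For $d=1$, the coordinates of $p$ sum to zero, so $(\tau_ip)_i=-(1+\lambda)p_i$. For the induction step, apply $\tau_j$ with $j\ne i$. The new coordinate $j$ has exactly one summand of degree $d+1$, namely $\lambda(wp)_i$. ∎

## 4 A Variety with Prescribed Automorphisms

Let $N=n+2$ and $x=(x_1,\dots,x_N)$, and let $t$ be another variable. For $b\in\{0,1\}$, put $P_b(x)=\sum_{j=1}^n x_j\beta_{b,j}$. Define $F\in\mathbb Z[\lambda,t,x]$ by
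$$F=\underbrace{x_1\cdots x_N}_{\text{Part 1}}+\underbrace{(1-t)\,q(P_0(x))+t\,q(P_1(x))}_{\text{Part 2}}+\underbrace{x_{N-1}^2+t\,x_{N-1}x_N+x_N^2+t(t-1)\sum_{l=1}^N\lambda^lx_l}_{\text{Part 3}}.$$
Part 1 dominates the degree in $x$, and Part 2 encodes $G$. Part 3 supplies the last two squares and removes linear symmetries.

By (1), $F$ is monic of degree two in each $x_l$. Write $F=x_l^2+b_lx_l+c_l$, where $b_l$ and $c_l$ do not involve $x_l$. The *Vieta involution* $s_l$ replaces $x_l$ by
$$-x_l-b_l=x_l-\frac{\partial F}{\partial x_l}$$
and keeps all other variables. It preserves $F$. So the group $W=\langle s_1,\dots,s_N\mid s_1^2=\dots=s_N^2=1\rangle$ acts by polynomial automorphisms over $\mathbb Z$, and it preserves
$$u=\lambda\,(t-\lambda)\,(F-\lambda^2).$$

**Theorem 4.1.** *Let $k$ be a field and let $A=k[\lambda,t,x,1/u]$.*

1. *If $L\supseteq k$ is a field and $\theta:A\to L[y_1,\dots,y_e]$ is an injective $k$-algebra homomorphism, then $\theta(A)\subseteq L$.*
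2. *Every $k$-algebra automorphism of $A$ equals $g^*$ for some $g\in W$.*

For the proof we pass to the generic level set of $F$. Let $c$ be a new variable, and put
$$K=k(\lambda,t,c),\qquad H=F-c,\qquad A_K=K[x]/(H).$$
Identifying $c$ with $F$ makes $A_K$ the localization of $k[\lambda,t,x]$ at the nonzero elements of $k[\lambda,t,F]$. Thus $A_K$ is the subring of $k(\lambda,t,x)$ generated by $K$ and $A$. The maps $s_l^*$ act $K$-linearly on $K[x]$ and $A_K$, and they fix $H$.

The first lemma is the degree comparison.

**Lemma 4.2.** *Let $R$ be a domain with a degree function, and let $\theta:K[x]\to R$ be a ring homomorphism with kernel contained in $(H)$. Put $d_l=\deg\theta(x_l)$ and $|\theta|=\sum_l d_l$. Suppose that at least three $d_l$ are positive and that $\deg\theta(H)<|\theta|$. Then $|\theta\circ s_i^*|<|\theta|$ for some $i$.*

*Proof.* All $\theta(x_l)$ are nonzero. The nonzero elements of $\theta(K)$ are units, so they have degree zero. Choose $i$ with $d_i$ maximal, and put
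$$d=\sum_{l\ne i}d_l,\qquad e=\max_{l\ne i}d_l.$$
Then $e\le d_i$. Also $e<d$, because at least two summands of $d$ are positive.

The polynomial $b_i$ is $\prod_{l\ne i}x_l$ plus terms of degree at most one in $x$. Hence $\deg\theta(b_i)=d$. The polynomial $c_i-c$ has degree at most two in $x$, so $\deg\theta(c_i-c)\le2e$.

Let $f=\theta(x_i)$ and $f'=\theta(s_i^*x_i)$. Then
$$f+f'=-\theta(b_i),\qquad ff'=\theta(c_i-c)-\theta(H).$$
The second identity gives
$$d_i+\deg f'\le\max\bigl(2e,\deg\theta(H)\bigr)<d_i+d,$$
so $\deg f'<d$. The first identity now forces $d_i=d$. Therefore $\deg f'<d_i$. ∎

The kernel of $\theta\circ s_i^*$ is again contained in $(H)$, and the image of $H$ is unchanged. So the lemma can be applied repeatedly. In particular:

> $(*)$ If $\theta:A_K\to R$ is injective, then for some $g\in W$ at most two of the elements $\theta(g^*x_l)$ have positive degree.

The second lemma deals with the two remaining variables. For $i\ne j$, let
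$$D_{ij}=K[x_l:l\ne i,j],\qquad U_{ij}=D_{ij}+D_{ij}x_i+D_{ij}x_j\subseteq A_K.$$
Since $H$ is monic in $x_i$, the ring $A_K$ is a free $D_{ij}$-module with basis $\{x_j^e,\ x_ix_j^e:e\ge0\}$.

**Lemma 4.3.** *Let $i\ne j$.*

1. *There is a degree function $\delta_{ij}$ on $A_K$ whose elements of degree at most zero are exactly those of $D_{ij}$. In particular, $A_K^\times=K^\times$.*
2. *Let $D_{ij}\to\Omega$ be an embedding into an algebraically closed field. Then $A_K\otimes_{D_{ij}}\Omega$ is a Laurent polynomial ring $\Omega[\xi,\xi^{-1}]$, in which $U_{ij}\otimes\Omega$ is the span of $1,\xi,\xi^{-1}$.*

*Proof.* Regard $H$ as a polynomial in $x_i,x_j$ over $D_{ij}$. Its top-degree form is
$$h=x_i^2+\mu x_ix_j+x_j^2,\qquad \mu\in\prod_{l\ne i,j}x_l+k[\lambda,t].$$

(1) A proper factorization of $h$ would give $h=(x_i+ax_j)(x_i+a'x_j)$ with $a,a'\in D_{ij}$ and $aa'=1$. Then $a,a'\in K$, which contradicts $\mu\notin K$. So $h$ is prime.

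For nonzero $f\in A_K$, let $\delta_{ij}(f)$ be the least degree in $x_i,x_j$ of a representative of $f$. A representative has least degree exactly when $h$ does not divide its top-degree form. As $h$ is prime, this property is preserved under products. Thus $\delta_{ij}$ is a degree function. A unit and its inverse both lie in $D_{ij}$, and hence in $K$.

(2) Let $\Omega_0\subseteq\Omega$ be the algebraic closure of the image of $k(\lambda,t,x_l:l\ne i,j)$. Since $\mu^2\ne4$, the form $h$ is a product of two independent linear forms over $\Omega_0$. Absorbing the linear terms of $F$ gives $F=\xi\eta+\nu$. Here $\nu\in\Omega_0$, and $\xi,\eta$ are affine coordinates on the $(x_i,x_j)$-plane.

The image of $c$ is transcendental over $\Omega_0$. So the equation $H=0$ becomes $\xi\eta=c-\nu\ne0$, and both assertions follow. ∎

*Proof of Theorem 4.1.* (1) The elements $\lambda$, $t-\lambda$ and $F-\lambda^2$ are units of $A$, so their images lie in $L$. Hence $\theta$ extends to an embedding $A_K\to L[y]$ with $\theta(K)\subseteq L$.

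Apply $(*)$ to the total degree in $y$. Replacing $\theta$ by $\theta\circ g^*$ does not change its image, so we may assume that $\theta(D_{ij})\subseteq L$ for some $i\ne j$. Let $\Omega$ be an algebraic closure of $L$. By Lemma 4.3(2), $\theta$ induces an $\Omega$-algebra homomorphism $\Omega[\xi,\xi^{-1}]\to\Omega[y]$. The unit $\xi$ must map to a constant. Thus $\theta(A_K)\subseteq\Omega\cap L[y]=L$.

(2) Let $\theta$ be an automorphism of $A$, extended to its fraction field. By Lemma 4.3(1), the subfield generated by the units of $A$ is exactly $K$. Therefore $\theta(K)=K$, and $\theta$ restricts to an automorphism of $A_K$. We may compose $\theta$ with elements of $W$, and we aim to reach the identity.

**Lifting to the polynomial ring.** Apply $(*)$ to $\delta_{12}$. We may then assume that $\theta(D_{ij})\subseteq D_{12}$ for some $i\ne j$. Both rings have transcendence degree $N-2$ over $K$. So every element of $\theta^{-1}(D_{12})$ is algebraic over $D_{ij}$, and therefore has $\delta_{ij}$-degree at most zero. This proves $\theta(D_{ij})=D_{12}$.

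Let $\Omega$ be an algebraic closure of the fraction field of $D_{12}$, and embed $D_{ij}$ into $\Omega$ through $\theta$. Then $\theta$ induces an $\Omega$-isomorphism between the two Laurent polynomial rings given by Lemma 4.3(2). Such an isomorphism sends the generator to a scalar multiple of the other generator or of its inverse. Hence it maps $U_{ij}\otimes\Omega$ onto $U_{12}\otimes\Omega$. Each of $U_{ij}$ and $U_{12}$ is spanned by part of a basis of $A_K$, so $\theta(U_{ij})=U_{12}$.

It follows that $(\theta(x_i),\theta(x_j))$ arises from $(x_1,x_2)$ by an invertible affine transformation over $D_{12}$. The same formulas, together with $\theta:D_{ij}\to D_{12}$, define a ring automorphism $\Theta$ of $K[x]$ that induces $\theta$. In particular,
$$\Theta(K)=K,\qquad \Theta(H)=\kappa H\quad\text{for some }\kappa\in K^\times.$$

**Lowering the degree to one.** Now use the total degree in $x$ on $K[x]$. All $\Theta(x_l)$ have positive degree, and $\deg\Theta(H)=N$. So Lemma 4.2 applies as long as $|\Theta|>N$. After further Vieta involutions, every $\Theta(x_l)$ has degree one. The following claim, proved below, finishes the argument.

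**Claim 4.4.** *Let $\Theta$ be a $k$-algebra automorphism of $K[x]$ with $\Theta(K)=K$ and $\Theta(H)=\kappa H$ for some $\kappa\in K^\times$. If every $\Theta(x_l)$ has degree one, then $\Theta$ is the identity.*

This proves Theorem 4.1. ∎

*Proof of Claim 4.4.* Let $\sigma$ be the restriction of $\Theta$ to $K$. We compare coefficients in $\Theta(H)=\kappa H$.

In degree $N$, unique factorization gives $\Theta(x_l)=\varepsilon_lx_{\pi(l)}+\alpha_l$, where $\pi$ is a permutation and $\prod_l\varepsilon_l=\kappa$. Since $N-1>2$, the terms of degree $N-1$ show that all $\alpha_l$ vanish.

The coefficients of the squares give $\varepsilon_l^2=\kappa$. Hence $\kappa^N=\kappa^2$. So $\kappa$ and all $\varepsilon_l$ are roots of unity in $K$, and they lie in $k$.

The linear terms give
$$\sigma\bigl(t(t-1)\bigr)\,\sigma(\lambda)^l\,\varepsilon_l=\kappa\,t(t-1)\,\lambda^{\pi(l)}.\tag{2}$$
Dividing consecutive equations, we obtain
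$$\sigma(\lambda)=\frac{\varepsilon_l}{\varepsilon_{l+1}}\,\lambda^{\pi(l+1)-\pi(l)}\qquad(1\le l<N).\tag{3}$$
Thus $\pi(l+1)-\pi(l)$ does not depend on $l$. So $\pi$ is either the identity or the reversal $l\mapsto N+1-l$.

In $H$, the monomials $x_1x_2$, $x_1x_3$ and $x_2x_3$ have coefficient $-\lambda$, and $x_{N-1}x_N$ has coefficient $t$. The reversal would give $-\sigma(\lambda)\varepsilon_1\varepsilon_2=\kappa t$. This is impossible, since $\sigma(\lambda)\in k(\lambda)$ by (3). Hence $\pi$ is the identity.

The coefficients of $x_1x_3$ and $x_2x_3$ now give $\varepsilon_1=\varepsilon_2$. By (3), $\sigma(\lambda)=\lambda$ and all $\varepsilon_l$ have a common value $\varepsilon$. The coefficient of $x_{N-1}x_N$ gives $\sigma(t)=t$. Then (2) yields $\varepsilon=\kappa=\varepsilon^2$, so $\varepsilon=\kappa=1$. Finally, the constant term gives $\sigma(c)=c$. ∎

## 5 Reduction from HN to Iso and PolyEquiv

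We first show how $W$ realizes the group $G$. For $b\in\{0,1\}$, define a homomorphism $\rho_b:W\to C_m$ by
$$\rho_b(s_j)=\tau_{b,j}\quad(j\le n),\qquad \rho_b(s_{N-1})=\rho_b(s_N)=1.$$
The image of $(\rho_0,\rho_1)$ is $G$. For $v\in\mathbb Z[\lambda]^m$, define ideals of $\mathbb Z[\lambda,t,x]$ by
$$J_b=(t-b,\ x_{N-1},\ x_N),\qquad I_b(v)=J_b+\bigl(\text{entries of }P_b(x)-v\bigr).$$

**Lemma 5.1.** *For all $g\in W$, we have $g^*I_b(\rho_b(g)v)=I_b(v)$.*

*Proof.* It suffices to treat the generators $g=s_l$. Every partial derivative of Part 1 with respect to an $x_l$ is divisible by $x_{N-1}$ or $x_N$. Therefore, modulo $J_b$,
$$\frac{\partial F}{\partial x_j}\equiv\langle P_b(x),\beta_{b,j}\rangle\quad(j\le n),\qquad \frac{\partial F}{\partial x_{N-1}}\equiv\frac{\partial F}{\partial x_N}\equiv0.$$
So $s_l^*J_b=J_b$. By (1), we also have $s_l^*P_b(x)\equiv\rho_b(s_l)P_b(x)$. Hence
$$s_l^*\bigl(P_b(x)-\rho_b(s_l)v\bigr)\equiv\rho_b(s_l)\bigl(P_b(x)-v\bigr)\pmod{J_b}.$$
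The matrix $\rho_b(s_l)$ is invertible over $\mathbb Z[\lambda]$, which proves the lemma. ∎

Let $r=m+3$. For $w\in C_m$, define a vector of $r$ polynomials by
$$a^w=\Bigl(t(t-1),\ \ x_{N-1},\ \ x_N,\ \ (1-t)\bigl(P_0(x)-p\bigr)+t\bigl(P_1(x)-wp\bigr)\Bigr).$$
By the Chinese remainder theorem, an ideal containing $t(t-1)$ is determined by its images at $t=0$ and $t=1$. So the entries of $a^w$ generate $I_0(p)\cap I_1(wp)$.

Introduce variables $y=(y_1,\dots,y_{2r})$ and put
$$E_w=u\cdot\sum_{j=1}^r y_j\,a^w_j-1\ \in\ \mathbb Z[\lambda,t,x,y].$$
The variables $y_{r+1},\dots,y_{2r}$ do not occur in $E_w$. They provide room to change the generators of an ideal.

*Proof of Theorem 2.1.* We take $M=N+2+2r$, $E=E_1$ and $E_S=E_{w_S}$, where $1$ denotes the identity of $C_m$. The polynomial $E_S$ is computable from $S$ by Lemma 3.1.

**Geometry of the hypersurfaces.** Work over any field. The polynomial $E_w$ has degree one in $y$, and its $y$-free part is $-1$. A factor not involving $y$ must divide $-1$, so $E_w$ is absolutely irreducible. The identity
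$$\sum_j y_j\frac{\partial E_w}{\partial y_j}-E_w=1$$
shows that the hypersurface is smooth. Solving for $y_1$ shows that it is rational.

**Forward direction.** Suppose that $S$ is solvable, and let $w=w_S$. Then there is $g\in W$ with $\rho_0(g)=1$ and $\rho_1(g)=w$. By Lemma 5.1, the entries of $a=a^1$ and $a'=g^*a^w$ generate the same ideal of $\mathbb Z[\lambda,t,x]$. So each step of
$$\binom a0\longmapsto\binom a{a'}\longmapsto\binom 0{a'}\longmapsto\binom{a'}0$$
is a sequence of elementary row operations over that ring. Let $T\in\mathrm{GL}_{2r}(\mathbb Z[\lambda,t,x])$ be their product, and set
$$\Phi(\lambda,t,x,y)=\bigl(g(\lambda,t,x),\ (T^{-1})^{\mathsf T}y\bigr).$$
This is a polynomial automorphism over $\mathbb Z$. Since $g^*u=u$,
$$E_w\circ\Phi=u\cdot y^{\mathsf T}T^{-1}\binom{a'}0-1=u\cdot y^{\mathsf T}\binom a0-1=E_1.$$

**Reverse direction.** Write $B_w=k[\lambda,t,x,y]/(E_w)$. Suppose that $\theta:B_w\to B_1$ is a $k$-algebra isomorphism, where $w=w_S$. We show that $S$ is solvable. After extending scalars, we may assume that $k$ is algebraically closed.

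Let $A$ be as in Theorem 4.1, and let $L$ be its fraction field. The element $u$ is invertible in $B_w$, so $B_w=A[y]/(E_w)$. We use the following claim, whose proof closes this section.

**Claim 5.2.** *For every $w\in C_m$, the ring $B_w$ contains $A$ and embeds into $B_w\otimes_AL$, which is a polynomial ring over $L$. In this ring, $B_w\cap L=A$.*

By Theorem 4.1(1) and Claim 5.2, we have $\theta(A)\subseteq B_1\cap L=A$. The same holds for $\theta^{-1}$. Thus $\theta$ restricts to an automorphism of $A$. By Theorem 4.1(2), this restriction is $g^*$ for some $g\in W$.

Let $X=\{u\ne0\}\subseteq k^{N+2}$, and let $Z_b(v)\subseteq k^{N+2}$ be the zero set of $I_b(v)$. A point of $X$ lifts to a zero of $E_w$ exactly when some $a_j^w$ is nonzero there. So the projection of $\{E_w=0\}$ to $X$ has image
$$X\setminus\bigl(Z_0(p)\cup Z_1(wp)\bigr).$$
The isomorphism $\{E_1=0\}\to\{E_w=0\}$ lies over $g$, so $g$ maps the first image onto the second. Moreover, $g$ preserves both $X$ and $t$. By Lemma 5.1,
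$$Z_0(\rho_0(g)p)\cap X=Z_0(p)\cap X,\qquad Z_1(\rho_1(g)p)\cap X=Z_1(wp)\cap X.\tag{4}$$

We next check that, for $v$ in the orbit of $p$, the set $Z_b(v)\cap X$ determines the image of $v$ in $k[\lambda]^m$. Since $\beta_{b,j}=e_j$ for $j\le m$, the set $Z_b(v)$ has a point above every value of $\lambda$. On this set we have $F=q(v)=q(p)$, and so
$$u=\lambda(b-\lambda)\bigl(q(p)-\lambda^2\bigr).$$
This is a nonzero polynomial in $\lambda$, because $q(p)$ has degree at most one. Therefore $Z_b(v)\cap X$ has a point above all but finitely many values of $\lambda$. Evaluating $P_b$ at these points recovers $v$.

Now (4) gives $\rho_0(g)p=p$ and $\rho_1(g)p=wp$ in $k[\lambda]^m$. By Lemma 3.2, $\rho_0(g)=1$ and $\rho_1(g)=w$. Hence $(1,w_S)\in G$, and $S$ is solvable. ∎

*Proof of Claim 5.2.* For $j\in\{2,3\}$, set $y_j=1/(ua_j^w)$ and set all other $y$-variables to zero. This defines $A$-algebra homomorphisms
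$$B_w\to A[1/x_{N-1}],\qquad B_w\to A[1/x_N].$$
In particular, $A\to B_w$ is injective. As $B_w$ is a domain, it embeds into its localization $L[y]/(E_w)$. Eliminating $y_1$ identifies this ring with $L[y_2,\dots,y_{2r}]$.

Let $f\in B_w\cap L$, and write $a'f=a$ with $a,a'\in A$ and $a'\ne0$. Both homomorphisms send $f$ to $a/a'$. Hence $f\in A[1/x_{N-1}]\cap A[1/x_N]$. This intersection equals $A$, because $A$ is a unique factorization domain in which $x_{N-1}$ and $x_N$ have no common prime factor. ∎

## A Mihailova's Construction with Reflections

We use the Novikov–Boone theorem in the following form.

**Theorem A.1** ([Boo59]; see [Rot95, Chapter 12]). *There is a finitely presented group $\Gamma$ such that every r.e. set many-one reduces to the set of words representing the identity of $\Gamma$.*

*Proof of Lemma 3.1.* Let $\Gamma$ have generators $\gamma_1,\dots,\gamma_h$, and put $m=2h+2$. For a word $\gamma$ in these generators, let $\hat\gamma\in C_m$ be obtained by substituting $\gamma_i\mapsto\tau_{2i-1}\tau_{2i}$. Let $\mathcal R\subseteq C_m$ be the finite set obtained in this way from the relators of $\Gamma$. Then
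$$C_m/\langle\!\langle\mathcal R\rangle\!\rangle=\Gamma'*\langle\tau_{m-1}\rangle*\langle\tau_m\rangle,\tag{5}$$
where $\Gamma'$ is generated by $\tau_1,\dots,\tau_{2h}$.

The group $\Gamma'$ arises from $\Gamma$ by successive amalgamated products. At step $i$, we attach a dihedral group along $\langle\gamma_i\rangle$. Its rotation $\tau_{2i-1}\tau_{2i}$ is taken to have the same order as $\gamma_i$, finite or infinite. Factors embed into amalgamated products, so $\Gamma$ embeds into $\Gamma'$.

As the pairs $(\tau_{0,j},\tau_{1,j})$, take first the pairs $(\tau_i,\tau_i)$ for $i\in[m]$, and then
$$(\tau_i,\ v\tau_iv^{-1})\qquad(i\in[m],\ v\in\mathcal R).$$
Let $\mathcal N$ be the normal closure in $C_m$ of the elements $\tau_iv\tau_iv^{-1}$. The two entries of each generator of $G$ agree modulo $\mathcal N$. Conversely, $G$ contains the diagonal and the elements $(1,\tau_iv\tau_iv^{-1})$, so it contains $\{1\}\times\mathcal N$. Therefore
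$$(1,w)\in G\iff w\in\mathcal N.$$

Since $\mathsf{HN}_{\mathbb Z}$ is r.e., we can compute from $S$ a word $\gamma$ that is trivial in $\Gamma$ exactly when $S$ is solvable. Put $w_S=\hat\gamma\,\tau_m\,\hat\gamma^{-1}\tau_m$.

If $\gamma$ is trivial, then $\hat\gamma\in\langle\!\langle\mathcal R\rangle\!\rangle$. Every element of $\mathcal R$ is central modulo $\mathcal N$, so $\hat\gamma$ is too. Hence $w_S\in\mathcal N$.

Conversely, suppose that $w_S\in\mathcal N$. Since $\mathcal N\subseteq\langle\!\langle\mathcal R\rangle\!\rangle$, the element $\hat\gamma\in\Gamma'$ commutes with $\tau_m$ in the free product (5). This forces $\hat\gamma=1$ in $\Gamma'$, and so $\gamma=1$ in $\Gamma$. ∎
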